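\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\Qpb}{{\overline{\mathbb{Q}}_p}}
\newcommand{\Cp}{{\mathbb{C}_p}}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\let\le=\leqslant \let\ge=\geqslant

\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
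\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{qna}{Question A}
\newtheorem*{qnb}{Question B}

\begin{document}

\title[Non-vanishing of central values]{A positive proportion of Gan--Gross--Prasad \\ central values are non-zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the automorphic representations of a definite unitary group $U(n)\times U(n+1)$ of fixed level and growing weight. For every $n$ and every CM field, we prove that a positive proportion of them have non-zero central Rankin--Selberg $L$-value. The proof takes place in a mod $p$ Iwasawa algebra, where we find $p$-adic Hecke operators whose principal symbols are powers of the Hamiltonians of an explicit integrable system.
\end{abstract}
\subjclass[2020]{11F67, 11F80, 16S34, 22E50}
\maketitle

\section{Introduction}

\subsection{Iwasawa algebras and forms of large weight}
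Ardakov and Wadsley \cite{AW} studied how the Iwasawa algebra of a compact $p$-adic group sits relative to the enveloping algebra and its centre. They proved that the two algebras are linearly disjoint in the distribution algebra, and that Verma modules are faithful over the Iwasawa algebra. Such results govern the action of the Iwasawa algebra on large algebraic representations, and Fu \cite{Fu} used this theory to obtain sharp upper bounds for the number of Bianchi forms of growing weight. Here we compare the centre of the enveloping algebra with an algebra of Hecke operators, viewed as matrices over the Iwasawa algebra. We obtain \emph{lower} bounds, of the right order of magnitude, for the number of non-vanishing central $L$-values.

Non-vanishing for a positive proportion of a family is known in many cases of small degree, by the method of mollified moments: see for example \cite{IS}, \cite{KMV}, \cite{WW}. Much less is known for the $L$-functions of degree $n(n+1)$ in the Gan--Gross--Prasad conjecture. Non-vanishing twists exist \cite{BLZZ}, \cite{BCZ}, and Nelson and Venkatesh \cite{NV} computed a first moment with one factor fixed. For $U(2,1)\times U(1,1)$, in a family of size about $(kN)^3$ in which only the larger factor is averaged, Michel, Ramakrishnan and Yang \cite{MRY} found $\gg (kN)^{\delta}$ non-zero values for a small $\delta>0$. We know of no earlier positive proportion result for $U(n)\times U(n+1)$ with $n\ge2$.

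\subsection{The main result}\label{Main}
Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $\A$ be the ring of adeles of $F^+$. Let $W$ be a totally positive definite Hermitian space over $F$ of dimension $n\ge1$, and give $F$ the norm form. Put
\[\mb{H}=U(W)\ \subset\ \mb{G}=U(W)\times U(W\oplus F)\qquad\mbox{and}\qquad e=[F^+:\mathbb{Q}](n+1)^2,\]
where $\mb{H}$ is embedded diagonally. An irreducible automorphic representation $\pi$ of $\mb{G}(\A)$ has a base change $\Pi_n\boxtimes\Pi_{n+1}$ to $\GL_n\times\GL_{n+1}$ over $F$. Its component $\pi_\infty$ has a highest weight $\lambda$, which is a tuple of integers. We write $|\lambda|$ for the largest of their absolute values.

Fix any compact open subgroup $U$ of $\mb{G}(\A_f)$. Let $\mathcal{F}(k)$ be the set of $\pi$ with $\pi^U\neq0$ and $|\lambda|\le k$. Weyl's dimension formula gives $|\mathcal{F}(k)|=O(k^e)$. In $\S\ref{PfA}$ we prove

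\begin{thma}
There is $c>0$ such that, for all large $k$, at least $ck^e$ members of $\mathcal{F}(k)$ have $\Pi_n$ and $\Pi_{n+1}$ cuspidal and
\[L(1/2,\Pi_n\times\Pi_{n+1})\neq0.\]
In particular, these form a positive proportion of $\mathcal{F}(k)$.
\end{thma}

The representations that we count have non-zero period over $\mb{H}$. The constant $c$ depends on $F$, $W$ and $U$, and we do not make it explicit.

\subsection{Two related results}\label{Related}
Let $p$ be any sufficiently large prime that splits completely in $F$. Then $U=U^p\K$, where $\K$ is a product of groups $\GL_n(\Zp)$ and $\GL_{n+1}(\Zp)$. Let $U(p^r)\subset U$ be the principal congruence subgroup of level $p^r$. Our method also works in the level aspect, with the same exponent.

\begin{thmb}
There is $c>0$ such that, for all large $r$, at least $cp^{re}$ automorphic representations $\pi$ of $\mb{G}(\A)$ have $\pi_\infty$ trivial, $\pi^{U(p^r)}\neq0$, $\Pi_n$ and $\Pi_{n+1}$ cuspidal, and $L(1/2,\Pi_n\times\Pi_{n+1})\neq0$.
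\end{thmb}

Both theorems rest on a statement about the Iwasawa algebra $\Lambda$ of the first congruence kernel of $\K$. The measures on $\mb{G}(F^+)\backslash\mb{G}(\A_f)/U^p$ form a free $\Lambda$-module of some finite rank $h$. The Hecke operators away from $p$ therefore generate a closed commutative subalgebra $\T$ of $M_h(\Lambda)$. The graded ring of $\Lambda/p\Lambda$ is a polynomial ring, with an $m\times m$ matrix of variables $X$ for each factor $\GL_m(\Zp)$ of $\K$. Let $X^{(p)}$ be the matrix of their $p$-th powers, and define polynomials $P_{i,a}$ by
\begin{equation}\label{Ham}
\tr\big((\epsilon X+X^{(p)})^i\big)=\sum_{a=0}^i\epsilon^aP_{i,a}(X)\qquad(1\le i\le m).
\end{equation}

\begin{thmc}
For each $P_{i,a}$ there are $s\ge0$ and $f\in\T$ such that the principal symbol of $f$ modulo $p$ is the scalar matrix $P_{i,a}^{p^s}$.
\end{thmc}

The $P_{i,a}$ are the Hamiltonians of Mishchenko and Fomenko \cite{MF}, with the argument shifted by its own Frobenius twist. There are exactly $e$ of them with $a\ge1$, and $e$ is also the dimension of the $p$-adic manifold $(\mb{G}/\mb{H})(F^+\otimes\Qp)$. We show in $\S\ref{Indep}$ that they stay algebraically independent modulo the Lie algebra of $\mb{H}$. The Hecke translates of the period then span a space of the largest possible order of growth, so many eigenforms must have non-zero period.

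Theorem C is a special case of the local Theorem \ref{Symbols}, whose proof uses three earlier ideas. Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS} showed that the centre of the enveloping algebra acts on completed cohomology through Sen polynomials. Sorgdrager \cite{So} expanded the symbols of Casimir elements for $\GL_2$ in powers of the symbol of a uniformiser, and used the coefficients to bound Gelfand--Kirillov dimensions. Finally, $\S\S\ref{Cyc}$--$\ref{Descent}$ adapt the method of Tate and Sen \cite{Ta}, \cite{Sen}, \cite{BC}, with an estimate in the style of \cite{ChCo}. The new step is to show that power sums of Sen weights are close to ghost components of Witt vectors over $\T$. This lets us realise each coefficient separately as the symbol of an element of $\T$.

\subsection{Future work}
Our argument sums over all weights up to $k$, and it loses a constant factor. It leaves two questions open.

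\begin{qna}
Does a positive proportion of central values survive in each single weight, provided that the weight is large, far from the walls, and has an $\mb{H}$-fixed vector?
\end{qna}

\begin{qnb}
Is the central value non-zero for a proportion tending to one of those $\pi\in\mathcal{F}(k)$ that are $\mb{H}$-distinguished at every place?
\end{qnb}

\section{Generalities on Iwasawa algebras}\label{Gen}

\subsection{Filtrations}\label{Filt}
Let $p$ be an odd prime, and let $v$ be the valuation on $\Cp$ with $v(p)=1$. In $\S\ref{Gen}$ and $\S\ref{SenSec}$, $\K$ is any finite product of general linear groups over $\Zp$, and $G$ is the kernel of reduction modulo $p$ in $\K$. Let $E_1,\ldots,E_d$ be the matrix units, which form a basis of the $\Zp$-Lie algebra $\fr{g}$ of $\K$. Put $g_l=\exp(pE_l)$ and $b_l=g_l-1$.

The group $G$ is uniform, and its Iwasawa algebra $\Lambda$ consists of the series $\sum_{\alpha\in\mathbb{N}^d}a_\alpha\mb{b}^\alpha$ with $a_\alpha\in\Zp$. We write $\Omega=\Lambda/p\Lambda$ and denote reduction modulo $p$ by a bar. For the filtration by powers of the maximal ideal we have $\gr\Omega=\Fp[x_1,\ldots,x_d]$, where $x_l$ is the symbol of $b_l$ \cite[Chapter 7]{DDMS}. We write $\ord$ and $\gr$ for the order and the principal symbol in this filtration.

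For an integer $q\ge p$ define
\[v_q\Big(\sum a_\alpha\mb{b}^\alpha\Big)=\min_\alpha\big(v(a_\alpha)+|\alpha|/q\big),\qquad |\alpha|=\alpha_1+\cdots+\alpha_d.\]
Let $D_q$ be the completion of $\Lambda[1/p]$ for $v_q$. By \cite[Theorem 4.5]{ST}, $D_q$ is a Banach algebra and
\[\gr D_q=\Fp[\epsilon^{\pm1},x_1,\ldots,x_d],\]
where $\epsilon$ is the symbol of $p$. We write $\gr_q$ for symbols in this ring. All these filtrations extend to matrices by taking the minimum over the entries.

\subsection{Algebraic representations}\label{AlgRep}
We will check identities in $D_q$ on algebraic representations.

\begin{lem}
Every algebraic representation of $\K$ is a continuous $D_q$-module. An element of $D_q$ that kills all of them is zero.
\end{lem}
\begin{proof}
Such a representation has a lattice on which $G$ acts trivially modulo $p$. This gives the first statement.

Write $g\in G$ as $g_1^{t_1}\cdots g_d^{t_d}=1+p\sum y_lE_l$. Then $y_l\in t_l+p\Zp\langle t\rangle$, so the Tate algebras $\Zp\langle y\rangle$ and $\Zp\langle t\rangle$ coincide. The measure $\mb{b}^\alpha$ is an iterated finite difference at $t=0$, so it maps $\Zp\langle t\rangle$ into $\alpha!\,\Zp$. Since $v(\alpha!)\ge|\alpha|/p-d$, each $\sum a_\alpha\mb{b}^\alpha\in D_q$ defines a continuous functional on $\Qp\langle t\rangle$. If it kills all algebraic representations then it vanishes on polynomials in $y$, and hence everywhere. But its value on $\binom{t}{\alpha}$ is $a_\alpha$.
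\end{proof}

\subsection{Symbols of central elements}\label{Central}
Until the end of $\S\ref{SenSec}$ we fix one factor $\GL_m(\Zp)$ of $\K$ and assume that $p>m+1$. Let $E$ and $X$ be the $m\times m$ matrices formed by the $E_l$ and the $x_l$ that belong to this factor. The polynomials $P_{i,a}$ of \eqref{Ham} are non-zero, as one sees on diagonal matrices.

If $V$ is an irreducible algebraic representation with highest weight $(\lambda_1,\ldots,\lambda_m)$ on our factor, put $\kappa_l(V)=\lambda_l+1-l$. For each $i\ge0$ there is a central element $z_i\in U(\fr{g})$ of degree $i$, with leading term $\tr(E^i)$, that acts on every $V$ by $\sum_l\kappa_l(V)^i$. No denominators are needed: apply Newton's formulas to the coefficients of the Capelli determinant. We view $z_i$ in $D_q$ by means of $pE_l=\log(1+b_l)$. For $s\ge1$ put
\[q_s=p^s(p-1).\]

\begin{lem}
Let $j>s$ and $q=q_s$.
\begin{enumerate}[{(}a{)}]
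\item If $p^j$ divides $N$, then $\zeta_N=\sum_{k\ge0}(N\log(1+p))^kz_k/k!$ converges in $D_q$. It acts on $V$ by $\sum_l(1+p)^{N\kappa_l(V)}$.
\item Let $1\le i\le m$ and $\xi=\sum_{l=0}^i(-1)^{i-l}\binom{i}{l}\zeta_{lp^j}$. Then $v_q(\xi)<i(j-s)+1$ and
\[\gr_q\xi=\epsilon^{i(j-s-1)}\sum_{a=0}^i\epsilon^aP_{i,a}^{p^s}.\]
\end{enumerate}
\end{lem}
\begin{proof}
The series $\log(1+b_l)$ has exactly two terms of least valuation, those of degrees $p^s$ and $p^{s+1}$. Hence
\[v_q(E_l)=\tfrac{p}{p-1}-s-2<0\qquad\mbox{and}\qquad\gr_q(p^{s+2}E_l)=\epsilon x_l^{p^s}+x_l^{p^{s+1}}.\]
It follows that $v_q(z_k)\ge k(\frac{p}{p-1}-s-2)$. As $v(k!)\le k/(p-1)$, the $k$-th term of $\zeta_N$ has valuation at least $k(j-s)$. This proves (a).

In $\xi$ the terms with $k<i$ cancel, and those with $k=i$ add up to $(p^j\log(1+p))^iz_i$. Since $v_q(E_l)<0$, the symbol of this element is computed from the leading term $\tr(E^i)$, and is the one displayed in (b). Its valuation is $i(j-s)+i/(p-1)$. This is less than $i(j-s)+1$, so the terms with $k>i$ have larger valuation.
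\end{proof}

\subsection{Symbols of large powers}\label{Powers}
The symbol of a large $p$-power power does not involve $\epsilon$, unless that power is negligible.

\begin{lem}
Let $t\in M_h(\Lambda)$, and let $C$ and $L$ be positive integers. If $Q$ is a sufficiently large power of $p$ and $q=CQ$, then either $v_q(t^Q)>L$, or $\bar t^{\,Q}\neq0$ and $\gr_q(t^Q)=\gr(\bar t^{\,Q})$.
\end{lem}
\begin{proof}
The ratio $\ord(\bar t^{\,Q})/Q$ is non-decreasing along powers of $p$. Let $\mu\in[0,\infty]$ be its limit. Put $\mu'=\mu-C/3$ if $\mu$ is finite, and $\mu'=(L+1)C$ otherwise. Choose a power $Q_0$ of $p$ with $\ord(\bar t^{\,Q_0})\ge Q_0\mu'$, and an integer $q_0\ge\max(p,Q_0\mu')$. Then $v_{q_0}(t^{Q_0})\ge Q_0\mu'/q_0$, so $v_{q_0}(t^Q)\ge Q\mu'/q_0$ for $Q\ge Q_0$. Thus each term $a_\alpha\mb{b}^\alpha$ of each entry of $t^Q$ has $|\alpha|\ge Q\mu'-q_0v(a_\alpha)$. Once $q\ge3q_0$, this gives
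\[v_q(a_\alpha\mb{b}^\alpha)\ge\mu'/C+\tfrac23v(a_\alpha).\]
If $\mu=\infty$ we get $v_q(t^Q)>L$. Otherwise the terms with $p\mid a_\alpha$ have valuation at least $\mu/C+1/3$. The least valuation of the remaining terms is $\ord(\bar t^{\,Q})/q\le\mu/C$, so they alone determine the symbol.
\end{proof}

\subsection{Ghost components}\label{Ghost}
Let $\T$ be a closed commutative $\Zp$-subalgebra of $M_h(\Lambda)$. For $r\ge0$ define
\[\T^{[r]}=\Big\{\sum_{a=0}^rp^at_a^{p^{r-a}}\ :\ t_0,\ldots,t_r\in\T\Big\}.\]
This is the image of the $r$-th ghost map on the ring of Witt vectors of $\T$. It is therefore a compact subring of $\T$, and so a $\Zp$-subalgebra.

\begin{prop}
Fix non-zero polynomials $P_0,\ldots,P_i\in\Fp[x_1,\ldots,x_d]$ and positive integers $c,L,M$. Suppose that for every large $s$ there is $t\in\T^{[s-M]}$ such that $v_{q_s}(t)\le L$ and $\gr_{q_s}t$ is the scalar matrix $\epsilon^c\sum_a\epsilon^aP_a^{p^s}$. Then for every large $s$ there are $f_0,\ldots,f_i\in\T$ with $\gr\bar f_a=P_a^{p^s}$.
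\end{prop}
\begin{proof}
Put $Q=p^{s-M-L}$ and $C=p^{M+L}(p-1)$, so that $q:=q_s=CQ$. Write $\sim$ for equality up to an element of valuation $v_q>L$. Then $t\sim\sum_{a\le L}p^at_a^Q$ for some $t_a\in\T$.

Let $C'=(L+1)Cp^L$. The ideal $\fr{a}=\{u\in\T:\ord\bar u\ge C'\}$ has finite index and does not depend on $s$. We claim that $(t_a+u)^Q\sim t_a^Q$ if $u\in\fr{a}$ and $q\ge C'$. Indeed $v_q(u)\ge C'/q$. For $1\le l\le Q$, either $p^{L+1}$ divides $\binom{Q}{l}$, or $l\ge Q/p^L$ and then $v_q(u^l)\ge L+1$.

So we may take the $t_a$ from a fixed finite set, and for large $s$ Lemma \ref{Powers} applies to all of them. Discard the terms with $t_a^Q\sim0$. Each remaining term $p^at_a^Q$ has symbol $\epsilon^a\gr(\bar t_a^{\,Q})$. These symbols involve different powers of $\epsilon$ and cannot cancel. Hence $\gr_qt$ is the sum of those of least valuation. Comparing coefficients of $\epsilon^{c+a}$, we may take $f_a=t_{c+a}^Q$.
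\end{proof}

\section{Sen weights are close to ghost components}\label{SenSec}

\subsection{The cyclotomic tower}\label{Cyc}
Let $K$ be a finite tamely ramified extension of $\Qp(\mu_p)$. Put $K_j=K(\mu_{p^{j+1}})$ and $K_\infty=\bigcup K_j$. Let $\gamma$ be the generator of $\Gal(K_\infty/K)$ with cyclotomic character $1+p$, and let $R_j:K_\infty\to K_j$ be the normalised trace. We need Tate's estimates with an error that tends to zero with $p^{-j}$.

\begin{lem}
Let $j\ge0$ and $\delta=p^{-j}$.
\begin{enumerate}[{(}a{)}]
\item $v(\gamma y-y)\ge v(y)+\delta$ for $y\in K_j$.
\item $R_j$ extends continuously to $\widehat{K}_\infty$, and $v(R_jy)\ge v(y)-\delta$.
\item $\gamma-1$ is bijective on the kernel of this extension, and $v((\gamma-1)^{-1}y)\ge v(y)-\delta$ on that kernel.
\end{enumerate}
\end{lem}
\begin{proof}
Form a basis of $K$ over $\Qp(\mu_p)$ from powers of a uniformiser and lifts of a basis of the residue field. By tameness it is an orthogonal basis of $K_\infty$ over $\Qp(\mu_{p^\infty})$, and $\gamma$ fixes it. So we may assume that $K=\Qp(\mu_p)$.

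Let $\omega_l$ be a primitive $p^{l+1}$-th root of unity. Then $\varpi_l=\omega_l-1$ is a uniformiser of $K_l$, of valuation $p^{-l}/(p-1)$. We have $v(\gamma\varpi_j-\varpi_j)\ge pv(\varpi_j)=v(\varpi_j)+\delta$. Part (a) follows because powers of $\varpi_j$ form an orthogonal basis of $K_j$ over $\Qp$.

Next consider the $\gamma$-stable decomposition of $\mathcal{O}_{K_j}$-modules
\[\mathcal{O}_{K_\infty}=\mathcal{O}_{K_j}\oplus\bigoplus_{l>j}\bigoplus_{u=1}^{p-1}\omega_l^u\,\mathcal{O}_{K_{l-1}}.\]
The map $R_j$ is the first projection. Scaling by powers of $\varpi_j$ shows that all components of $y\in K_\infty$ have valuation at least $v(y)-\delta/2$. This gives (b). For $y\in K_{l-1}$ and $\eta=\omega_l^{pu}$ we have
\[(\gamma-1)(\omega_l^uy)=\omega_l^u\big((\eta-1)y+\eta(\gamma y-y)\big).\]
By (a) the first term dominates. So on $\omega_l^uK_{l-1}$ the map $\gamma-1$ raises valuations by exactly $v(\varpi_{l-1})\le\delta/2$. This gives (c).
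\end{proof}

\subsection{Universal descent}\label{Descent}
Write $\Gal_K$ for the absolute Galois group of $K$. Its maximal pro-$p$ quotient $\mathcal{P}$ is topologically finitely generated. Let $I$ be the augmentation ideal of $\Zp[[\mathcal{P}]]$. Fix $j$, and put $\delta=p^{-j}$ and $\theta=10\delta$. For $\xi\in\Zp[[\mathcal{P}]][1/p]$ define
\[w(\xi)=\sup\Big\{\min_t\big(v(c_t)+\theta k_t\big)\ :\ \xi=\sum_tc_ta_t,\ c_t\in\Qp,\ a_t\in I^{k_t}\Big\},\]
where the sums are finite and $k_t\ge0$. The separated completion for $w$ is a non-commutative Banach algebra $B$. The natural map $\sigma\mapsto[\sigma]$ from $\Gal_K$ to $B^\times$ is continuous, and $w([\sigma]-1)\ge10\delta$. Since $w$ is discretely valued, $B$ has an orthogonal basis. We give $B\widehat\otimes\Cp$ the tensor product norm, and let $\Gal_K$ act on the second factor only.

\begin{prop}
There is a unit $Y\in B\widehat\otimes\Cp$ such that the cocycle $\sigma\mapsto Y^{-1}[\sigma]\sigma(Y)$ is trivial on $\Gal_{K_\infty}$, and its value $u$ at $\gamma$ satisfies $u\in B\otimes K_j$ and $w(u-1)\ge4\delta$.
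\end{prop}
\begin{proof}
Suppose that a continuous cocycle $\phi$ has $w(\phi(\sigma)-1)\ge A\ge10\delta$ on $\Gal_{K_\infty}$. Choose a finite Galois extension $K'/K_\infty$ such that $w(\phi(\sigma)-1)\ge A+1+5\delta$ on $\Gal_{K'}$. By \cite[Proposition 9]{Ta} there is $\alpha\in K'$ of trace $1$ with $v(\alpha)\ge-5\delta$. Put $Y_1=\sum\sigma(\alpha)\phi(\sigma)$, where $\sigma$ runs over lifts of the elements of $\Gal(K'/K_\infty)$. Then $w(Y_1-1)\ge A-5\delta$. The cocycle relation gives $w(\phi(\sigma)\sigma(Y_1)-Y_1)\ge A+1$ for $\sigma\in\Gal_{K_\infty}$. So twisting by $Y_1$ replaces $A$ by $A+1$.

Start from $\phi(\sigma)=[\sigma]$, iterate, and pass to the limit. We obtain a cocycle on $\Gal_K$ that is trivial on $\Gal_{K_\infty}$. Its values are fixed by $\Gal_{K_\infty}$, so they lie in $B\widehat\otimes\widehat{K}_\infty$ by the Ax--Sen--Tate theorem. Its value $u$ at $\gamma$ has $w(u-1)\ge5\delta$.

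The estimates of Lemma \ref{Cyc} persist after tensoring with $B$. Write $u=1+u'+u''$, where $u'\in B\otimes K_j$ and $R_ju''=0$. Then $w(u')\ge4\delta$ and $A:=w(u'')\ge4\delta$. Put $Z=(1-\gamma)^{-1}u''$, so that $w(Z)\ge A-\delta$. We have
\[(1+Z)^{-1}u(1+\gamma Z)=1+u'+Z',\quad w(Z')\ge\min\big(w(Z)+4\delta,\,2w(Z)\big)\ge A+2\delta.\]
Both components of $Z'$ have valuation at least $A+\delta$. So twisting by $1+Z$ keeps $w(u')\ge4\delta$ and increases $A$ by at least $\delta$. Iterating and passing to the limit finishes the proof.
\end{proof}

For a positive multiple $N$ of $p^j$ put $u_N=u\,\gamma(u)\cdots\gamma^{N-1}(u)$. We give the cyclotomic character Hodge--Tate weight $1$.

\begin{cor}
Let $\rho$ be a Hodge--Tate representation of $\Gal_{\Qp}$ over a finite extension $K'$ of $\Qp$, with weights $\kappa_1,\ldots,\kappa_m$. Suppose that $\rho|_{\Gal_K}$ comes from a continuous homomorphism $B\to M_m(K')$. Then
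\[\tr\rho(u_N)=\sum_l(1+p)^{N\kappa_l}\qquad\mbox{in }K'\otimes K_j.\]
\end{cor}
\begin{proof}
Let $T$ be the operator $\xi\mapsto u\gamma(\xi)$ on $B\otimes K_j$. By Lemma \ref{Cyc}(a), $T-1$ raises $w$ by at least $\delta$. By the binomial theorem $T^{p^j}-1$ raises it by at least $1$. As $u_N=T^N(1)$, we get $w(u_N-1)\ge1$. So under any homomorphism $K'\otimes K_j\to\Cp$, the eigenvalues of $\rho(u_N)$ lie in $1+p\mathcal{O}_{\Cp}$, which is torsion-free.

The columns of $\rho(Y)$ form a basis of $(\rho\otimes\Cp)^{\Gal_{K_\infty}}\cong\bigoplus_l(K'\otimes\widehat{K}_\infty)(\kappa_l)$, in which $\gamma^N$ has matrix $\rho(u_N)$. These columns are $\gamma$-finite vectors. By Sen's theory \cite{Sen} they lie in $\bigoplus_l(K'\otimes K_{j'})(\kappa_l)$ for some $j'$. Hence $\rho(u_N)^{p^{j'}}$ is conjugate to $\diag((1+p)^{Np^{j'}\kappa_l})$. By torsion-freeness the eigenvalues of $\rho(u_N)$ are the $(1+p)^{N\kappa_l}$.
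\end{proof}

\subsection{Algebras of Galois type}\label{GalType}
Let $\T$ be a closed commutative $\Zp$-subalgebra of $M_h(\Lambda)$. It acts on $V^h$ for each irreducible algebraic representation $V$ of $\K$ over $\Qpb$. A \emph{point} $y$ is a choice of $V$ together with a character of $\T$ that occurs in $V^h$. We denote the character by $y$ too.

\begin{defn}
We say that $\T$ is \emph{of Galois type}, for our fixed factor of $\K$, if
\begin{enumerate}[{(}i{)}]
\item $\T$ acts semisimply on each $V^h$;
\item each point $y$ carries a Hodge--Tate representation $\rho_y:\Gal_{\Qp}\to\GL_m(\Qpb)$ with weights $\kappa_1(V),\ldots,\kappa_m(V)$;
\item there is a map $\tau:\Gal_{\Qp}\to\T$ with $y\circ\tau=\tr\rho_y$ for all $y$.
\end{enumerate}
\end{defn}

By (i) and Lemma \ref{AlgRep}, the map $\T\to\prod_y\Qpb$ is injective. It is a closed embedding because $\T$ is compact. In particular $\tau$ is continuous.

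Let $J_0$ be the kernel of the augmentation $\T\to M_h(\Fp)$. Then $v_q\ge1/q$ on $J_0$, and $v\circ y\ge1$ on $J_0$ for every point $y$. So the points have only finitely many reductions. As $p>m$, the same holds for the semisimplified reductions of the $\rho_y$. These are tame, so we can fix a field $K$ as in $\S\ref{Cyc}$ over which they all become trivial. Then each $\rho_y|_{\Gal_K}$ factors through $\mathcal{P}$. Thus $\tau$ extends to a continuous linear map $\Zp[[\mathcal{P}]]\to\T$ with $\tau(ab)=\tau(ba)$.

\begin{lem}
Let $\nu=h(2^m-1)$.
\begin{enumerate}[{(}a{)}]
\item $\tau(I^k)\subseteq J_0^{\lfloor k/\nu\rfloor}$, and for each $y$ the sets $p^{-\lfloor k/\nu\rfloor}\rho_y(I^k)$ are bounded uniformly in $k$.
\item $\tau(a^{p^r})\in\T^{[r]}$ for all $a\in\Zp[[\mathcal{P}]]$ and $r\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal{R}$ be the $\T$-span of the image of $\Zp[[\mathcal{P}]]$ in $\prod_yM_m(\Qpb)$. The trace maps $\mathcal{R}$ into $\T$. Since $p>m$, Newton's formulas show that the characteristic polynomial of each element of $\mathcal{R}$ has coefficients in $\T$.

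(a) Let $J$ be the ideal of those $t\in\T$ with $v(y(t))>0$ for all $y$. Its elements are topologically nilpotent. So its image in $M_h(\Fp)$ consists of commuting nilpotent matrices, and $J^h\subseteq J_0$. The trace maps the ideal $I\mathcal{R}$ into $J$, by the choice of $K$. By the Cayley--Hamilton theorem, $a^m\in J\mathcal{R}$ for all $a\in I\mathcal{R}$. The Nagata--Higman theorem \cite{Hi} says that a non-unital algebra of characteristic $p>m$ satisfying $a^m=0$ has zero $(2^m-1)$-th power. Hence $I^{2^m-1}\mathcal{R}\subseteq J\mathcal{R}$, and $I^\nu\mathcal{R}\subseteq J_0\mathcal{R}$. Both claims follow.

(b) Write $\det(1-Ta)=\prod_{l\ge1}(1-t_lT^l)$ in $\T[[T]]$. Logarithmic differentiation gives $\tau(a^{p^r})=\sum_{l\mid p^r}l\,t_l^{p^r/l}$.
\end{proof}

\subsection{A sum over cyclic words}\label{Necklace}
Assume that $\T$ is of Galois type. Fix $j_0$ with $p^{j_0}\ge20\nu(p-1)$. We regard the elements $\zeta_N$ of $\S\ref{Central}$ as scalar matrices.

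\begin{prop}
Let $L$ be a positive integer and $M=L+5$. Let $s\ge M$, $j=s+j_0$ and $q=q_s$. For each multiple $N\ge0$ of $p^j$ there is $t\in\T^{[s-M]}$ with
\[v_q(p^M\zeta_N-t)>L+M.\]
\end{prop}
\begin{proof}
We may assume that $N>0$, because $\zeta_0=m$. Use the algebra $B$ and the element $u$ of $\S\ref{Descent}$ for this $j$. Our choice of $j_0$ gives $2\theta\le1/(\nu q)$. So by Lemma \ref{GalType}(a),
\begin{equation}\label{decay}
v_q(\tau(a))\ge2\theta k-1\qquad\mbox{for all }a\in I^k.
\end{equation}
Thus $\tau$ extends to a map $B\to M_h(D_q)$ that lowers valuations by at most $1$. By the same lemma, each $\rho_y$ extends continuously to $B$. For $\xi\in B$, continuity shows that $\tau(\xi)$ acts on the $y$-eigenspace of $V^h$ by $\tr\rho_y(\xi)$.

Let $\ell:K_j\to\Qp$ be the composite of $R_0$ with a linear projection $K\to\Qp$ that maps $\mathcal{O}_K$ onto $\Zp$. It is $\gamma$-invariant, fixes $1$, and lowers valuations by at most $2$. By Corollary \ref{Descent}, $(\tau\otimes\ell)(u_N)$ and $\zeta_N$ agree on every $V^h$. So Lemma \ref{AlgRep} gives
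\[\zeta_N=(\tau\otimes\ell)(u_N).\]

Write $\sim$ for equality up to an element of valuation $v_q>L$. Approximate $u$, with an error of valuation greater than $L+3$, by a finite sum $\sum_ta_t\otimes c_t$ in which $a_t\in I^{k_t}$, $c_t\in K_j$ and $v(c_t)\ge-\theta k_t$. Then
\[\zeta_N\sim\sum_{\mb{t}}\ell(c_{\mb{t}})\,\tau(a_{\mb{t}}),\qquad a_{\mb{t}}=a_{t_0}\cdots a_{t_{N-1}},\quad c_{\mb{t}}=\prod_{l=0}^{N-1}\gamma^l(c_{t_l}),\]
where $\mb{t}=(t_0,\ldots,t_{N-1})$ runs over all words of length $N$.

Rotating a word does not change $\tau(a_{\mb{t}})$. Because $\gamma^N$ is trivial on $K_j$, it replaces $c_{\mb{t}}$ by $\gamma(c_{\mb{t}})$. So the summand is constant on rotation orbits. Consider an orbit of size $o$, and put $k=\sum_lk_{t_l}$. It contributes $o\,\ell(c_{\mb{t}})\,\tau(a_{\mb{t}})$, where $a_{\mb{t}}$ is an $(N/o)$-th power and
\[v\big(o\,\ell(c_{\mb{t}})\big)\ge v(o)-\theta k-2.\]
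By \eqref{decay} the contribution has valuation at least $v(o)+\theta k-3$. We may therefore discard it unless $v(o)+\theta k\le L+3$. In that case $p^Mo\,\ell(c_{\mb{t}})\in\Zp$ and $p^{s-M}$ divides $N/o$. By Lemma \ref{GalType}(b), $p^M$ times the contribution lies in the $\Zp$-algebra $\T^{[s-M]}$. Let $t$ be the sum of these elements.
\end{proof}

\subsection{Symbols of elements of $\T$}\label{Symbols}

\begin{thm}
Suppose that $p>m+1$ and that $\T$ is of Galois type. For $1\le i\le m$, $0\le a\le i$ and all large $s$, there is $f\in\T$ such that $\gr\bar f$ is the scalar matrix $P_{i,a}^{p^s}$.
\end{thm}
\begin{proof}
Put $L=ij_0+1$, $M=L+5$ and $j=s+j_0$. Let $\xi$ be as in Lemma \ref{Central}(b), so that $v_{q_s}(\xi)<L$. By Proposition \ref{Necklace} there is $t\in\T^{[s-M]}$ with $v_{q_s}(p^M\xi-t)>L+M$. Hence $v_{q_s}(t)\le L+M$ and
\[\gr_{q_s}t=\epsilon^{M+i(j_0-1)}\sum_a\epsilon^aP_{i,a}^{p^s}.\]
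The integers $L$, $M$ and $j_0$ do not depend on $s$. Now apply Proposition \ref{Ghost}.
\end{proof}

\section{The Hamiltonians are algebraically independent}\label{Indep}

\subsection{A Jacobian}\label{Jac}
For a square matrix $X$ of size $n+1$, let $X^\flat$ be its upper left block of size $n$. Consider the coefficients of $\epsilon,\epsilon^2,\ldots,\epsilon^i$ in the polynomials
\[\tr\big((\epsilon X+Y)^i\big)\quad(1\le i\le n+1),\qquad\tr\big((\epsilon X^\flat+Y^\flat)^i\big)\quad(1\le i\le n).\]
There are $(n+1)^2$ of them. Let $\mathcal{J}(X,Y)\in\mathbb{Z}[X,Y]$ be their Jacobian determinant with respect to the entries of $X$.

\begin{lem}
The polynomial $\mathcal{J}$ is non-zero.
\end{lem}
\begin{proof}
We work over $\mathbb{C}$. For $X=\left(\begin{smallmatrix}A&b\\c&*\end{smallmatrix}\right)$ with $A=X^\flat$, consider the complex
\[0\longrightarrow\fr{gl}_n\xrightarrow{\ \alpha_X\ }\fr{gl}_{n+1}\xrightarrow{\ \beta_X\ }\mathbb{C}^{2n+1}\longrightarrow0.\]
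Here $\alpha_X(S)=[\diag(S,0),X]$. The coordinates of $\beta_X(Z)$ are $\tr(X^iZ)$ for $0\le i\le n$ and $\tr(A^iZ^\flat)$ for $0\le i<n$.

Suppose that $b$ is a cyclic vector for $A$. If $\alpha_X(S)=0$ then $S$ commutes with $A$ and kills $b$, so $S=0$. A linear relation among the coordinates of $\beta_X$ is an identity $f(X)=\diag(g(A),0)$ with $\deg f\le n$ and $\deg g<n$. The last basis vector is cyclic for $X$ and is killed by $f(X)$. So $f=0$, and then $g=0$. Counting dimensions, the complex is exact. By transposition it is also exact if the row $c$ is cyclic for $A$.

Let $\Sigma$ be the cone on which neither $b$ nor $c$ is cyclic. It is cut out by one polynomial in $(A,b)$ and one in $(A,c)$. A common factor of these would involve only $A$, and would define a hypersurface of matrices with no cyclic vector. But such matrices have codimension at least $3$. So $\Sigma$ has codimension at least $2$, and we can choose $X$ and $Y$ spanning a plane that meets $\Sigma$ only at $0$.

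On the corresponding projective line, the kernels of $\beta$ form a subbundle of $\fr{gl}_{n+1}\otimes\mathcal{O}$, which $\alpha$ identifies with $\fr{gl}_n\otimes\mathcal{O}(-1)$. A vector $Z$ in the kernel of the Jacobian matrix at $(X,Y)$ satisfies $\beta_{\epsilon X+Y}(Z)=0$ for all $\epsilon$. So it is a global section of this subbundle, and $Z=0$.
\end{proof}

\subsection{Restriction to the graph of Frobenius}\label{AlgInd}

\begin{prop}
If $p$ is large in terms of $n$, then the $(n+1)^2$ polynomials
\[P_{i,a}(X)\quad(1\le a\le i\le n+1),\qquad P_{i,a}(X^\flat)\quad(1\le a\le i\le n)\]
are algebraically independent over $\Fp$.
\end{prop}
\begin{proof}
The entries of $X^{(p)}$ have zero derivative, so the Jacobian determinant of these polynomials is $\mathcal{J}(X,X^{(p)})$. Take $p>\deg\mathcal{J}$ such that $\mathcal{J}$ is non-zero modulo $p$. The substitution $Y=X^{(p)}$ sends distinct monomials of $\mathcal{J}$ to distinct monomials. So the Jacobian is non-zero, and this implies algebraic independence.
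\end{proof}

\section{Non-vanishing of periods}

\subsection{Automorphic input}\label{Input}
We return to the notation of $\S\ref{Main}$. Fix a prime $p>n+2$ that splits completely in $F$ and satisfies Proposition \ref{AlgInd}. Discarding finitely many more primes, we may assume that
\[U=U^p\K,\qquad\K=\big(\GL_n(\Zp)\times\GL_{n+1}(\Zp)\big)^{[F^+:\mathbb{Q}]},\]
and that $\mb{H}$ is embedded by $g\mapsto(g,\diag(g,1))$ at each place above $p$. Let $\K_{\mb{H}}$ and $H$ be the intersections of $\K$ and $G$ with $\mb{H}$. Fix an isomorphism $\Qpb\cong\mathbb{C}$. Fix also a finite set $S$ of primes, not containing $p$, outside which $F$ is unramified and $U$ is hyperspecial. Call a prime $\fr{q}$ of $F$ \emph{good} if it is split over $F^+$ and does not lie above $S\cup\{p\}$.

Let $\pi$ be an automorphic representation of $\mb{G}(\A)$ with $\pi^{U^p}\neq0$ and $\pi_\infty\cong V$. Let $m\in\{n,n+1\}$. We use the following known results.
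\begin{enumerate}[{(}a{)}]
\item The factor of $\pi$ of rank $m$ has a weak base change $\Pi_m$, with the infinitesimal character determined by $V$. It is an isobaric sum of conjugate self-dual discrete representations. See \cite[Corollaire 5.3]{La} and \cite[Theorem 2.2]{Gu}.
\item There is a continuous semisimple representation $\rho_{\pi,m}:\Gal_F\to\GL_m(\Qpb)$, unramified outside $S\cup\{p\}$. At a good $\fr{q}$ its Frobenius eigenvalues are the Satake parameters times $(N\fr{q})^{(m-1)/2}$, so its trace is the eigenvalue of the standard Hecke operator $T_{\fr{q},m}$. At the place of $F$ that defines a given factor $\GL_m(\Zp)$ of $\K$, it is Hodge--Tate with weights $\kappa_l(V)$. It is crystalline above $p$ if $\pi^U\neq0$. By construction it is reducible unless $\Pi_m$ is cuspidal. See \cite{CH} and \cite[Theorem 2.3]{Gu}.
\item If $\Pi_n$ and $\Pi_{n+1}$ are cuspidal and the integral over $\mb{H}(F^+)\backslash\mb{H}(\A)$ is non-zero on $\pi$, then $L(1/2,\Pi_n\times\Pi_{n+1})\neq0$. This is one direction of the Gan--Gross--Prasad conjecture; see \cite{BLZZ} and \cite[Theorem 1.1.5.1]{BCZ}.
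\end{enumerate}

The references for (c) require $\Pi_m$ to be distinguished by $\GL_m$ over $F^+$ with respect to $\eta^{m+1}$, where $\eta$ is the quadratic character of $F/F^+$. This is automatic here. By \cite{Fl}, $\Pi_m$ is distinguished with respect to $\eta^b$ for some $b$. Its archimedean components are induced from distinct characters $(z/\bar z)^a$ with $2a\equiv m+1\pmod 2$, and this forces $b\equiv m+1\pmod 2$ by \cite{Ke}.

\subsection{Proof of Theorem C}\label{PfC}
Let $\X=\mb{G}(F^+)\backslash\mb{G}(\A_f)/U^p$. The group $\K$ acts on this profinite set with finitely many orbits and finite stabilisers. So the torsion-free group $G$ acts freely, and $\Zp[[\X]]\cong\Lambda^h$ as a right $\Lambda$-module. Hecke operators act on measures by transposition. Let $\T\subset M_h(\Lambda)$ be the closed subalgebra generated by the $T_{\fr{q},m}$ for good $\fr{q}$.

The space $V^h=\Zp[[\X]]\otimes_\Lambda V$ is dual to the space of maps $\phi:\X\to V^*$ such that $\phi(xg)=g^{-1}\phi(x)$ for $g\in G$. Such a map and a vector $z\in V$ define the automorphic form
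\begin{equation}\label{dict}
x_\infty x_f\longmapsto\langle x_\infty^{-1}x_p\,\phi(x_f),z\rangle.
\end{equation}
This Hecke-equivariant construction gives all forms of level $U^pG$ and type $V$ at infinity. So $\T$ acts semisimply on $V^h$, and each point comes from some $\pi$ with $\pi_\infty\cong V$.

The traces of the $\rho_{\pi,m}$ define a continuous map $\tau_m:\Gal_F\to\prod_y\Qpb$. It sends Frobenius elements at good primes into the closed subring $\T$, and these elements are dense. So $\tau_m$ takes values in $\T$. Restricting to decomposition groups, we see that $\T$ is of Galois type for every factor of $\K$. Theorem C now follows from Theorem \ref{Symbols}. \qed

\subsection{Hecke translates of the period}\label{Period}
Put $\N=\Zp[[\X/H]]$. A continuous function $\Phi$ on $\X/H$ restricts to a locally constant function on $\mb{H}(F^+)\backslash\mb{H}(\A_f)$. Let $\Delta(\Phi)$ be its integral for the invariant probability measure. This is a finite sum with rational weights, so $\Delta\in\N[1/p]$. It is invariant under $\K_{\mb{H}}$, and it is non-zero because $\Delta(1)=1$.

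\begin{prop}
Let $\Delta'\in\N$ be non-zero modulo $p$. There is $c>0$ with the following property. For every large $r$ there are $R\ge cp^{re}$, elements $t_1,\ldots,t_R\in\T$, and functions $\Phi_1,\ldots,\Phi_R:\X/HG^{p^r}\to\Zp$ such that the matrix $(\Delta'(t_a\Phi_b))$ lies in $\GL_R(\Zp)$.
\end{prop}
\begin{proof}
We have $\N/p\N=(\Omega/\Omega I_H)^h$, where $I_H$ is the augmentation ideal of $H$. Give it the filtration by powers of the maximal ideal of $\Omega$. By using an ordered basis of $G$ that ends with a basis of $H$, we see that $\gr(\N/p\N)=\mathcal{S}^h$, where $\mathcal{S}$ is the quotient of $\gr\Omega$ by the linear forms coming from $H$. At each place above $p$ these forms are the entries of $X'+X^\flat$, where $X'$ and $X$ are the matrices of variables of sizes $n$ and $n+1$. So $\mathcal{S}$ is the polynomial ring in the $e$ entries of the matrices $X$, and $P_{i,a}(X')$ maps to $\pm P_{i,a}(X^\flat)$.

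By Theorem C and Proposition \ref{AlgInd}, there are $f_1,\ldots,f_e\in\T$ whose symbols are scalar and have algebraically independent images $s_1,\ldots,s_e$ in $\mathcal{S}$. For $\mu\in\mathbb{N}^e$ the reduction of $f^\mu\Delta'$ has symbol $s^\mu\gr\overline{\Delta'}$. These symbols are linearly independent over $\Fp$, because $\mathcal{S}^h$ is torsion-free.

Let $t_1,\ldots,t_R$ be the monomials $f^\mu$ for which this symbol has degree less than $p^r$. Then $R\ge cp^{re}$ for large $r$. Every non-trivial linear combination of the $\overline{t_a\Delta'}$ has order less than $p^r$. On the other hand, the kernel of $\N/p\N\to\Fp[\X/HG^{p^r}]$ consists of elements of order at least $p^r$, since $g^{p^r}-1=(g-1)^{p^r}$ in $\Omega$. So the $t_a\Delta'$ have linearly independent images in $\Fp[\X/HG^{p^r}]$. Let the $\Phi_b$ lift a dual family of functions.
\end{proof}

We convert this into a count of eigenforms as follows. Let $\mathcal{A}$ be a finite-dimensional space of continuous $\Qpb$-valued functions on $\X/H$, on which $\T$ acts semisimply. Let $f_0\in\T$. If $\Phi=\sum_y\Phi_y$ is the decomposition of $\Phi\in\mathcal{A}$ into eigenvectors, then $\Delta(f_0t\Phi)=\sum_yy(f_0)y(t)\Delta(\Phi_y)$. This proves the following

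\begin{lem}
The rank of the pairing $(t,\Phi)\mapsto\Delta(f_0t\Phi)$ on $\T\times\mathcal{A}$ is at most the number of characters $y$ such that $y(f_0)\neq0$ and $\Delta$ is non-zero on the $y$-eigenspace of $\mathcal{A}$.
\end{lem}

\subsection{Reducible Galois representations}\label{Red}
To secure cuspidality we need to discard a small set.

\begin{lem}
The number of $\pi\in\mathcal{F}(k)$ such that $\rho_{\pi,n}$ or $\rho_{\pi,n+1}$ is reducible is $o(k^e)$.
\end{lem}
\begin{proof}
Fix $m$ and $0<a<m$. Suppose that $\rho=\rho_{\pi,m}$ has a summand $\rho'$ of dimension $a$, and put $\psi=(\det\rho')^m(\det\rho)^{-a}$. This character is crystalline above $p$ and unramified outside $S\cup\{p\}$. Its reduction lies in a fixed finite set, because the points of $\T$ have finitely many reductions. For a given highest weight $\lambda$ there are boundedly many possibilities for its Hodge--Tate weights. Two such characters with the same reduction and weights differ by a character of the maximal abelian pro-$p$ extension of $F$ unramified outside $S$, which is finite. So for each $\lambda$ there are at most $C$ possibilities for $\psi$, with $C$ independent of $\lambda$.

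Fix a good prime $\fr{q}$, and consider Satake parameters $(\alpha_1,\ldots,\alpha_m)$ at $\fr{q}$ up to scaling and permutation. The parameter of $\pi$ lies in one of at most $C$ sets of the form
\[Z_c=\{\alpha:(\alpha_1\cdots\alpha_a)^m=c\,(\alpha_1\cdots\alpha_m)^a\mbox{ for some ordering}\}.\]
Each $Z_c$ is closed and has Plancherel measure zero.

The parameters of the forms of level $U$ and weight $\lambda$, when such forms exist, become equidistributed for the Plancherel measure as the distance of $\lambda$ from the walls tends to infinity. We recall the standard reason; compare \cite[\S1]{CC}. Let $T$ be a spherical Hecke operator at $\fr{q}$ supported on matrices of unit determinant. Its trace is a fixed finite combination of values of the character of $V$ at elements of $\mb{G}(F^+)$. The non-central elements contribute $o(\dim V)$, by Weyl's character formula. The central ones lie in $U$, and contribute $T(1)$ times a quantity independent of $T$. So the normalised trace tends to $T(1)$.

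The parameters lie in a fixed compact set, and so do the relevant values of $c$. By passing to convergent subsequences of these values, we see that the mass of $Z_c$ tends to zero uniformly in $c$. Finally, the weights within a bounded distance of the walls contribute $O(k^{e-1})$ representations.
\end{proof}

\subsection{Proof of Theorem A}\label{PfA}
Let $\Delta'$ be a scalar multiple of $\Delta$ that lies in $\N$ but not in $p\N$. Take $t_a$ and $\Phi_b$ from Proposition \ref{Period}. Replace each $\Phi_b$ by its average over the finite group $\K_{\mb{H}}/H$. This does not change $\Delta'(t_a\Phi_b)$, and the denominators that it introduces are bounded independently of $r$.

We now approximate $\Phi=\Phi_b$ by an algebraic function. Let $x\K$ be one of the finitely many orbits on $\X$, and let $\Gamma\subset\K$ be the finite stabiliser of $x$. Write $g\in\K$ as $(g',g'')$, with components of sizes $n$ and $n+1$. Then
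\[\Phi(xg)=\Psi\big(g''\diag(g',1)^{-1}\big),\]
where $\Psi$ depends only on the $e$ matrix entries modulo $p^{r+1}$. Extend $\Psi$ by zero to $\mathbb{Z}_p^e$. On $\Zp$-valued functions of period $p^{r+1}$, the $p^{r+1}$-th power of each difference operator is divisible by $p$. So we can truncate the Mahler expansion of $\Psi$ to get a polynomial of degree at most $Cp^r$ whose values agree with those of $\Psi$ modulo $p|\Gamma|\Zp$. Here $C$ does not depend on $r$. Average the resulting function of $g$ over left translation by $\Gamma$, and do the same on every orbit.

We obtain a $\K_{\mb{H}}$-invariant function $\Phi'_b$ on $\X$ with $\Phi'_b\equiv\Phi_b$ modulo $p$. On each orbit it is a sum of matrix coefficients of representations with $|\lambda|\le Cp^r$. The matrix $(\Delta'(t_a\Phi'_b))$ is still invertible.

Given a large $k$, choose $r$ with $Cp^r\le k<Cp^{r+1}$. Let $\mathcal{A}$ be the span of the functions $x\mapsto\langle\phi(x),z\rangle$, where $V$ has $|\lambda|\le k$, the vector $z\in V$ is fixed by $\mb{H}$, and $\phi:\X\to V^*$ is $\K$-equivariant. The $\Phi'_b$ lie in $\mathcal{A}$, because $\K_{\mb{H}}$ is Zariski dense in $\mb{H}$. By Lemma \ref{Period}, $\Delta$ is non-zero on $\gg k^e$ distinct eigenspaces of $\mathcal{A}$.

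Since $z$ is fixed by $\mb{H}$, the form \eqref{dict} agrees on $\mb{H}(\A)$ with $\langle\phi(x_f),z\rangle$. So $\Delta$ computes its period. Hence $\gg k^e$ members of $\mathcal{F}(k)$ have non-zero period. By Lemma \ref{Red}, all but $o(k^e)$ of them have both Galois representations irreducible. For these, $\Pi_n$ and $\Pi_{n+1}$ are cuspidal by $\S\ref{Input}$(b), and the central value is non-zero by $\S\ref{Input}$(c). \qed

\subsection{Proof of Theorem B}
The last proof provides an eigenfunction $\Phi_0$ with $\Delta(\Phi_0)\neq0$ whose two Galois representations are irreducible. For $m\in\{n,n+1\}$ choose $m^2$ elements $\sigma_{m,a}\in\Gal_F$ whose images in the representation of dimension $m$ span the matrix algebra. Put
\[f_0=\prod_m\det\big(\tau_m(\sigma_{m,a}\sigma_{m,b})\big)_{a,b}\in\T.\]
This element has non-zero eigenvalue on $\Phi_0$, so $f_0\Delta\neq0$. Apply Proposition \ref{Period} to a suitable scalar multiple $\Delta'$ of $f_0\Delta$. Then apply Lemma \ref{Period} to the space of all functions on $\X/HG^{p^{r-1}}$. These are automorphic forms of level $U(p^r)$ that are trivial at infinity.

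We obtain $\gg p^{re}$ representations $\pi$ with non-zero period whose Hecke characters $y$ satisfy $y(f_0)\neq0$. We have $y\circ\tau_m=\tr\rho_{\pi,m}$, by continuity and the density of Frobenius elements. So the matrices $\rho_{\pi,m}(\sigma_{m,a})$ are linearly independent, and $\rho_{\pi,m}$ is irreducible. The theorem follows from $\S\ref{Input}$(b) and (c). \qed

\end{document}
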